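\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\db}{\bar\partial}
\title{A monodromy criterion for isotriviality of\\ symplectically aspherical families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a complete family of projective manifolds whose polarization vanishes on all $2$-spheres in a fiber.
We prove that it is isotrivial if and only if its monodromy on the fundamental group of the fiber and on the rational homology of the universal cover is finite.
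This extends the classical criteria for curves and abelian varieties, without using a Torelli theorem.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $S$ be a connected smooth projective variety over $\C$, $f:X\to S$ a smooth projective morphism with connected fibers of dimension $n\geq1$, $L$ an $f$-ample line bundle, $F$ a fiber of $f$, and $\omega\in H^2(F,\R)$ the first Chern class of $L|_F$.
We call $f$ {\it isotrivial} if all its closed fibers are isomorphic.
A basic problem in the theory of moduli is to recognize isotriviality from the monodromy.

Two cases are classical.
A family of abelian varieties is isotrivial if and only if $\pi_1(S)$ acts on $H_1(F,\Z)$ through a finite group.
A family of curves of genus $\geq2$ is isotrivial if and only if $\pi_1(S)\to\mathrm{Out}(\pi_1(F))$ has finite image.
Both criteria follow from the theorem of the fixed part (cf.\,\cite{Gri} and \cite{De}) and a Torelli theorem.

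Much less is known when no Torelli theorem is available.
Viehweg and Zuo pointed out that an infinitesimal Torelli theorem constrains the fundamental group of the base \cite{VZ}.
L\"u, Sun, and Zuo obtained such constraints for certain families of elliptic surfaces \cite{LSZ}.
The results closest to ours are those of Lawrence and Sawin \cite{LS} and of Javanpeykar, Kr\"amer, Lehn, and Maculan \cite{JKLM}.
Under suitable hypotheses, they show that a nonconstant family of subvarieties of a fixed abelian variety has big monodromy on cohomology twisted by characters.
Their method uses convolution on the abelian variety.

A general criterion needs some assumption on $F$.
For example, let $Y$ be a simply connected surface of general type.
The blow-ups of $Y$ at one point form a non-isotrivial family over $Y$ with no monodromy.
We shall assume that $\omega$ is {\it aspherical}, i.e., that it vanishes on the image of $\pi_2(F)\to H_2(F,\Z)$.
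This holds for every polarization of a $K(\pi,1)$ variety, and it is preserved by pull-back along finite morphisms.
Hence it covers, with the induced polarizations, all smooth subvarieties and ramified covers of abelian varieties, compact quotients of bounded symmetric domains, and iterated Kodaira fibrations.
See \cite{DDJ} for a study of this class of manifolds.

To state the criterion, we need some notation.
Let $\Delta$ be the quotient of $\pi_1(F)$ by a normal subgroup preserved by the monodromy, and let $F_\Delta\to F$ be the corresponding covering.
Put $H_\Delta=\bigoplus_{q\leq n}H_q(F_\Delta,\Q)$.
Consider the group of pairs consisting of an automorphism $\varphi$ of $\Delta$ and a graded $\varphi$-semilinear automorphism of the $\Q[\Delta]$-module $H_\Delta$.
Write $\mathrm{Out}(\Delta,H_\Delta)$ for its quotient by the pairs induced by elements of $\Delta$.
Lifting monodromy diffeomorphisms to $F_\Delta$ gives a homomorphism
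\begin{equation}\label{mono}
\pi_1(S)\to\mathrm{Out}(\Delta,H_\Delta).
\end{equation}
The following theorem solves the problem above for complete families with aspherical polarization.

\begin{thm}\label{main}
Suppose that $\omega$ is aspherical, and let $\Delta=\pi_1(F)$.
The following are equivalent:
\begin{description}
\item{(A)} $f$ is isotrivial.
\item{(B)} The homomorphism (\ref{mono}) has finite image.
\end{description}
\end{thm}

The universal cover can be replaced by a smaller one.

\begin{thm}\label{quot}
Let $\Delta$ be the quotient of $\pi_1(F)$ by a normal subgroup preserved by the monodromy.
Suppose that $\omega$ lies in the image of $H^2(\Delta,\R)$ and that $H^1(\Delta,\R)\to H^1(F,\R)$ is an isomorphism.
Then the conditions (A) and (B) for this $\Delta$ are equivalent.
\end{thm}

By Hopf's exact sequence, a class is aspherical if and only if it comes from $H^2(\pi_1(F),\R)$.
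Thus Theorem \ref{main} is a special case of Theorem \ref{quot}.

\begin{rem}
\begin{enumerate}
\item Nothing is assumed about the canonical bundle or the Hodge numbers of $F$.
The group $\pi_1(F)$ need not be linear or residually finite.
\item If $\omega$ is aspherical and $f$ is not isotrivial, Theorem \ref{main} shows that the monodromy is infinite already in the group of homotopy classes of self-equivalences of $F$.
In particular, it is infinite in the mapping class group.
\item If $\omega$ comes from the Albanese variety, one can take $\Delta=H_1(F,\Z)/\text{torsion}$.
Then $H_\Delta$ consists of the usual Alexander modules of $F$.
\item The properness of $S$ is essential in our proof.
We prove nothing for non-proper bases.
\end{enumerate}
\end{rem}

The implication (A) $\Rightarrow$ (B) is standard.
For the converse, we reduce to a family over a curve $C$ for which (\ref{mono}) is trivial, and we use the following ingredients.

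\begin{enumerate}
\item \underline{A quotient of $\pi_1(X)$}

Since the outer action is trivial, $\pi_1(C)$ lifts to the centralizer of $\Delta$ (cf.\,\cite[Section 4]{Nag}, where this is applied to an inertia group and a center-free $\Delta$).
Killing suitable lifts gives a quotient $G$ of $\pi_1(X)$ from which $\omega$ is pulled back.

\item \underline{Twisted canonical forms}

On the $G$-cover, the polarization has real powers with arbitrarily small exponent $s>0$.
This device is due to Gromov \cite{Gro}; see also \cite{Ma} and \cite{HS}.
The twisted $L^2$ holomorphic $n$-forms on the fibers form a bundle of Hilbert modules on $C$.
The main point of the paper is that this bundle is topologically trivial for small $s$.
The proof adapts the curvature computation of Berndtsson (cf.\,\cite{Be1} and \cite{Be2}) to a twist whose curvature need not be of type $(1,1)$.

\item \underline{From small powers to large powers}

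The degree of this bundle is a polynomial in $s$, so it vanishes identically.
From this we obtain an $f$-ample line bundle whose powers have numerically flat direct images, which forces $f$ to be isotrivial.
\end{enumerate}

Section \ref{twist} collects the facts on twisted forms that we need.
In Section \ref{reduction}, we prove (A) $\Rightarrow$ (B) and construct $G$.
Section \ref{trivial} proves the triviality of the bundle of twisted forms, and Section \ref{final} completes the proof of Theorem \ref{quot}.
In Section \ref{app}, we derive two statements of Section \ref{twist} from standard constructions.

\section{Twisted canonical forms}\label{twist}
We use bundles of Hilbert spaces with a unitary connection of scalar curvature form.
We write $d=\partial+\db$ for the covariant exterior derivative.
Locally, the operators below are scalar operators tensored with the identity.
Hence the Sobolev estimates, elliptic regularity, and the K\"ahler identities hold as usual.

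\begin{lem}\label{bundle}
Let $Y$ be a closed connected manifold, $\rho:\pi_1(Y)\to G$ a surjection, and $\Lambda$ a real closed $2$-form whose class lies in $\rho^*H^2(G,\R)$.
\begin{enumerate}
\item For each $s\in\R$, there are a finite von Neumann algebra $\mathcal{A}_s$ with a faithful normalized trace $\tau$, and a bundle $V_s$ of free Hilbert $\mathcal{A}_s$-modules of rank one on $Y$ with a unitary connection of curvature $-2\pi is\Lambda$.
\item Let $s_j\to0$, let $V_j$ be the twist of $V_{s_j}$ by a unitary character of $G$, and fix a nonprincipal ultrafilter.
The fiberwise ultraproduct $V_\infty$ of the $V_j$ is the flat bundle of a unitary representation of $G$.
Call a sequence of $V_j$-valued forms {\it bounded} if the forms and each of their covariant derivatives are bounded on compact sets, uniformly in $j$.
The pointwise ultralimit of a bounded sequence is smooth, and it is compatible with $d$ and with integrals of products over compact submanifolds.
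\end{enumerate}
\end{lem}

The proof is given in Section \ref{app}.
Now let $(F,\Omega)$ be a compact K\"ahler manifold of dimension $n$, and let $V$ be a Hilbert bundle on $F$ with curvature $-2\pi is\Omega$, where $s>0$.
For $V$-valued $n$-forms, put
$$Q(\xi,\xi')=i^{n^2}\int_F\xi\wedge\overline{\xi'}.$$
This Hermitian form satisfies $|Q(\xi,\xi')|\leq\|\xi\|\,\|\xi'\|$, and forms of different types are $Q$-orthogonal.
It equals the $L^2$ product on $(n,0)$-forms, and minus the $L^2$ product if one argument is a primitive $(n-1,1)$-form.
By Stokes' theorem,
\begin{equation}\label{stokes}
|Q(\xi,d\gamma)|\leq\|d\xi\|\,\|\gamma\|.
\end{equation}
Write $H$ for the space of holomorphic $V$-valued $n$-forms.
These forms are closed.
Let $P$ be the orthogonal projection onto $H$, so that $Q(\xi,u)=\langle P\xi,u\rangle$ for $u\in H$.

\begin{lem}\label{gap}
\begin{enumerate}
\item The $\db$-Laplacian $\Box$ is at least $2\pi sq$ on $(n,q)$-forms.
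\item Let $x$ be a smooth $(n,0)$-form with $Px=0$.
Then $\|dx\|^2\geq2\pi s\|x\|^2$, and $x=\partial\gamma$ for a smooth $(n-1,0)$-form $\gamma$ with
$$\|\db\gamma\|^2+2\pi s\|\gamma\|^2=\|x\|^2 .$$
\end{enumerate}
\end{lem}

\begin{proof}
Assertion 1 follows from the Bochner--Kodaira--Nakano identity.
The nonzero spectrum of $\Box$ on $(n,0)$-forms lies in its spectrum on $(n,1)$-forms, which gives the inequality in assertion 2.
Put $w=\db\,\Box^{-1}x$ and write $w=-i\Omega\wedge\gamma$.
Then $\db w=0$, $\db^*w=x$, and $\|w\|=\|\gamma\|$.
The K\"ahler identities give $\db^*w=\partial\gamma$ and $\partial^*w=-\db\gamma$.
The asserted equality is the Bochner--Kodaira--Nakano identity for $w$.
\end{proof}

We also need the following index formula, which is derived in Section \ref{app}.
We write $\td$ for the Todd class of the cotangent bundle along the fibers.

\begin{prop}\label{index}
Let $Y\to\Sigma$ be a $C^\infty$ family of compact K\"ahler manifolds $F$ over a closed oriented surface.
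Let $V$ be a bundle of free Hilbert $\mathcal{A}_s$-modules of rank one on $Y$, with a unitary connection of curvature $-2\pi i\Xi$.
Suppose that $\Xi$ is a real $2$-form which is K\"ahler on each fiber.
Then the spaces $H$ form a smooth bundle $\mathcal{H}$ of finitely generated Hilbert $\mathcal{A}_s$-modules on $\Sigma$, and
$$\dim_\tau H=\int_Fe^{\Xi}\,\td,\qquad \deg_\tau\mathcal{H}=\int_Ye^{\Xi}\,\td .$$
Here $\deg_\tau\mathcal{H}$ is the integral of $\frac{i}{2\pi}\tau(\text{curvature})$ for any $\mathcal{A}_s$-linear connection.
It depends only on the topological isomorphism class of $\mathcal{H}$.
\end{prop}

\section{First reduction}\label{reduction}
From now on, we are in the situation of Theorem \ref{quot}.

\begin{proof}[Proof of (A) $\Rightarrow$ (B)]
By \cite{FG}, an isotrivial family is a holomorphic fiber bundle.
Hence (\ref{mono}) factors through the group of connected components of the stabilizer of $\omega$ in $\mathrm{Aut}(F)$.
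This group is finite by \cite{Li}.
\end{proof}

Assume (B).
Any two points of $S$ lie in the image of a connected smooth projective curve, which we may replace by a finite cover.
Thus we may assume that $S=C$ is a curve of genus $g\geq2$ and that (\ref{mono}) is trivial.
Write $\Gamma=\pi_1(C)$, $I\subset\C[\Gamma]$ for the augmentation ideal, $\tilde C$ for the universal cover of $C$, and $\tilde X=X\times_C\tilde C$.
Let $W$ be the kernel of $H^2(X,\R)\to H^2(F,\R)$.

\begin{lem}\label{group}
There is a surjection $\rho:\pi_1(X)\to G$ with the following properties.
\begin{enumerate}
\item Some class $\lambda\in\rho^*H^2(G,\R)$ restricts to $\omega$ on $F$.
\item The space $W$ is spanned by $[F]$ and the classes $\rho^*a\cup f^*b$ with $a\in H^1(G,\Z)$ and $b\in H^1(C,\Z)$.
\item For every unitary representation $\mathcal{V}$ of $G$, the ideal $I^{n+1}$ annihilates $H^n(\tilde X,\mathcal{V})$.
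\end{enumerate}
\end{lem}

\begin{proof}
Since $\pi_2(C)=0$, dividing $\pi_1(X)$ by the kernel of $\pi_1(F)\to\Delta$ gives an extension
$$1\to\Delta\to\Pi\to\Gamma\to1.$$
The $\Pi$-cover $\hat X$ of $X$ is a bundle over $\tilde C$ with fiber $F_\Delta$.
As (\ref{mono}) is trivial, the standard generators of $\Gamma$ have lifts $\gamma_1,\dots,\gamma_{2g}\in\Pi$ which centralize $\Delta$ and act trivially on $H_q(\hat X,\Q)$ for $q\leq n$.
Let $N$ be the subgroup they generate.
Since $\Pi=\Delta N$, it is normal.
The element $z=\prod_i[\gamma_{2i-1},\gamma_{2i}]$ lies in $\Delta\cap N$, so it is central in $\Pi$.
The presentation of $\Gamma$ then shows that $\Delta\cap N=\langle z\rangle$.
Put $G=\Pi/N=\Delta/\langle z\rangle$.

We prove assertion 1.
Choose $\omega_\Delta\in H^2(\Delta,\R)$ mapping to $\omega$.
Compare the Hochschild--Serre spectral sequence of $\Pi$ with the Leray spectral sequence of $f$.
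The only obstruction to extending $\omega_\Delta$ to $\Pi$ lies in $H^2(\Gamma,H^1(\Delta,\R))=H^2(C,H^1(F,\R))$.
It vanishes because $\omega$ extends to $X$.

Let $c$ be a cocycle representing an extension.
For $\delta\in\Delta$, the function $\gamma\mapsto c(\gamma,\delta)-c(\delta,\gamma)$ is a homomorphism from the centralizer of $\delta$ to $\R$.
Hence it vanishes at $z\in[N,N]$.
If $z$ has infinite order, this says that $\omega_\Delta$ maps to zero in the Gysin sequence
$$H^2(G,\R)\to H^2(\Delta,\R)\to H^1(G,\R).$$
If $z$ has finite order, the first map is an isomorphism.
In both cases $\omega_\Delta$ comes from $G$.

Next, $\Gamma$ acts trivially on $H^1(F,\R)$, and the Leray spectral sequence degenerates (cf.\,\cite{De}).
Hence $H^1(X,\R)\to H^1(F,\R)$ is surjective and $W=H^1(X,\R)\cup f^*H^1(C,\R)$.
Every class in $H^1(X,\R)$ is a homomorphism on $\Pi$.
After subtracting a class from $C$, it kills every $\gamma_i$ and so comes from $G$.
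This proves assertion 2.

Finally, consider the $\Gamma$-equivariant spectral sequence
$$H^p\bigl(\Delta,\mathrm{Hom}(H_q(\hat X,\Q),\mathcal{V})\bigr)\Rightarrow H^{p+q}(\tilde X,\mathcal{V}).$$
The $\gamma_i$ act trivially on $\Delta$, on $\mathcal{V}$, and on $H_q(\hat X,\Q)$ for $q\leq n$.
So $\Gamma$ acts trivially on the $n+1$ graded pieces of $H^n(\tilde X,\mathcal{V})$, which proves assertion 3.
\end{proof}

\section{Triviality of the bundle of twisted forms}\label{trivial}
We begin with a curvature estimate.
Let $\Omega$ be a closed real $(1,1)$-form on $X$ which is K\"ahler on the fibers $F_t$.
Let $\Lambda$ be a closed real $2$-form with the same restriction to every fiber.
Let $V$ be a bundle as in Lemma \ref{bundle}, possibly twisted by a unitary character, with curvature $-2\pi is\Lambda$ and $0<s\leq1$.
Write $\mathcal{H}$ for the resulting bundle on $C$.

Fix a K\"ahler form $\nu$ on $C$.
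At each point, we use a coordinate $t$ with $\nu=i\,dt\wedge d\bar t$ at that point.
Let $v$ be the lift of $\partial/\partial t$ which is $\Omega$-orthogonal to the fibers; it is of type $(1,0)$.
The covariant Lie derivatives $\Lie_v$ and $\Lie_{\bar v}$ act on fiberwise forms and satisfy
\begin{equation}\label{leib}
\partial_tQ(\xi,\xi')=Q(\Lie_v\xi,\xi')+Q(\xi,\Lie_{\bar v}\xi').
\end{equation}
Thus $\nabla_t=P\Lie_v$ and $\nabla_{\bar t}=P\Lie_{\bar v}$ define a unitary connection on $\mathcal{H}$.
On sections of $\mathcal{H}$, consider the tensorial operators
$$\Theta=[\nabla_t,\nabla_{\bar t}],\qquad B=(1-P)\Lie_v,\qquad B'=(1-P)\Lie_{\bar v}.$$
Put $c=-i\Lambda(v,\bar v)$, and write $|u|^2$ for the volume form $i^{n^2}u\wedge\bar u$.

\begin{lem}\label{curv}
There is a constant $K\geq0$, equal to $0$ if $\Lambda=\Omega$, such that the following hold for $u\in\mathcal{H}_t$.
All constants depend only on $\Omega$, $\Lambda$, and $\nu$.
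\begin{enumerate}
\item $\|Bu\|=O(\|u\|)$ and $\|B'u\|=O(\sqrt s\,\|u\|)$.
\item The number
$$e(u)=\langle\Theta u,u\rangle-2\pi s\int_{F_t}c\,|u|^2+K\sqrt s\,\|u\|^2$$
is nonnegative.
\item For every smooth $V$-valued $n$-form $\xi$ on $F_t$,
$$|Q(Bu,\xi)|\leq e(u)^{1/2}\|\xi\|+O\bigl(s^{-1/2}\|u\|\,\|d\xi\|\bigr).$$
\end{enumerate}
\end{lem}

\begin{proof}
Assume that $\|u\|=1$, and extend $u$ to a local section of $\mathcal{H}$.
On the fibers, $[\Lie_v,d]$ is multiplication by $-2\pi is\,\iota_v(\Lambda-\Omega)$, and similarly for $\bar v$.
Hence $d(Bu)$ and $d(B'u)$ are $O(s)$, and they vanish if $\Lambda=\Omega$.
The form $B'u$ is of type $(n,0)$, so Lemma \ref{gap} gives $\|B'u\|=O(\sqrt s)$.

Write $Bu=x+y$, where $x$ is of type $(n,0)$ and $y$ is of type $(n-1,1)$.
The form $y$ is the contraction of $u$ with the Kodaira--Spencer form $\db v|_{F_t}$, so $\|y\|=O(1)$.
It is primitive, because $\Omega\wedge u$ and $\Lie_v\Omega$ vanish on the fibers.
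Write $x=\partial\gamma$ as in Lemma \ref{gap}.
By (\ref{stokes}),
$$\|x\|^2-\langle y,\db\gamma\rangle=Q(Bu,d\gamma)=O(s\|\gamma\|)=O(\sqrt s\,\|x\|).$$
Since $\|\db\gamma\|\leq\|x\|$, we obtain $\|x\|=O(1)$ and $\|\gamma\|=O(s^{-1/2})$.
This proves assertion 1.
It also gives
\begin{equation}\label{defect}
\|Bu-d\gamma\|^2=\|y-\db\gamma\|^2\leq\|y\|^2-\|x\|^2+K\sqrt s=-Q(Bu,Bu)+K\sqrt s,
\end{equation}
with $K=0$ if $\Lambda=\Omega$.

Next, we have $\Theta u=P[\Lie_v,\Lie_{\bar v}]u-P\Lie_vB'u+P\Lie_{\bar v}Bu$ and $[\Lie_v,\Lie_{\bar v}]=\Lie_{[v,\bar v]}+2\pi sc$.
The field $[v,\bar v]$ is vertical, so $\Lie_{[v,\bar v]}u$ is exact on the fiber and is $Q$-orthogonal to $u$.
Differentiating $Q(Bu,u)=Q(B'u,u)=0$ by (\ref{leib}), we find
$$\langle\Theta u,u\rangle=2\pi s\int_{F_t}c\,|u|^2+\|B'u\|^2-Q(Bu,Bu).$$
With (\ref{defect}), this gives $e(u)\geq\|Bu-d\gamma\|^2$.
Assertion 2 follows, and so does assertion 3 by (\ref{stokes}).
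\end{proof}

For the rest of this section, take $G$ and $\lambda$ as in Lemma \ref{group}, and let $\Omega$ represent $c_1(L)$.
The class $\lambda-[\Omega]$ lies in $W$.
By Lemma \ref{group}.2, it has a representative vanishing on every fiber.
Hence we can take $\Lambda$ in the class $\lambda$.

Fix $a\in H^1(G,\Z)$.
Let $\mathcal{P}$ be a Hermitian line bundle with connection on $X\times\R/\Z$ whose restriction to $X\times\{\theta\}$ is flat with holonomy $e^{2\pi i\theta a}$, and whose first Chern class is $\pm\rho^*a\cup[d\theta]$.
The bundle $V_s\otimes\mathcal{P}$ gives a bundle of twisted forms $\mathcal{H}^s$ on $C\times\R/\Z$.

Fix a sequence $(s_j,\theta_j)$ with $s_j>0$ and $s_j\to0$.
Write $V_j$ for the corresponding bundles on $X$.
Let $\mathcal{M}$ be the space of bounded sequences $\xi=(\xi_j)$ of $V_j$-valued $n$-forms on $\tilde X$ such that $d\xi_j=O(s_j)$ on every compact set.
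Restricting $\xi_j$ to the fibers and projecting, we obtain a section $P\xi_j$ over $\tilde C$.
Let $\mathcal{N}\subset\mathcal{M}$ consist of the sequences for which $P\xi_j\to0$ locally uniformly.
The group $\Gamma$ acts on both spaces by pull-back.
We often omit the index $j$.

\begin{lem}\label{unip}
$I^{n+1}\mathcal{M}\subset\mathcal{N}$.
\end{lem}

\begin{proof}
Suppose that $w\xi\notin\mathcal{N}$ for some $w\in I^{n+1}$ and $\xi\in\mathcal{M}$.
After passing to a subsequence, there are points $t_j\to t$ in $\tilde C$ and holomorphic $V_j$-valued $n$-forms $u_j$ of norm one on $F_{t_j}$ such that $|Q(w\xi_j,u_j)|$ is bounded away from $0$.
Identify nearby fibers by a local trivialization.
By elliptic estimates, the sequence $(u_j)$ is bounded.
Thus Lemma \ref{bundle} gives closed $V_\infty$-valued forms $\xi_\infty$ on $\tilde X$ and $u_\infty$ on $F_t$ with $Q(w\xi_\infty,u_\infty)\neq0$.
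But $w\xi_\infty$ is exact by Lemma \ref{group}.3 and the de Rham theorem.
This contradicts Stokes' theorem.
\end{proof}

Choose $\chi\in C_c^\infty(\tilde C)$ with $\sum_{h\in\Gamma}h^*\chi=1$.
For an $n$-form $\xi$ on $\tilde X$, put
$$A\xi=\sum_{h\in\Gamma}h^*(\chi P\xi).$$
This is a section over $C$.

\begin{lem}\label{bochner}
Let $\xi\in\mathcal{M}$ satisfy $I\xi\subset\mathcal{N}$, and put $\phi=A\xi$.
Then $\phi-P\xi\to0$ locally uniformly on $\tilde C$.
Moreover, for every $\xi'\in\mathcal{M}$, the function $q=\langle P\xi',\phi\rangle$ satisfies $q(t)-q(t')\to0$ locally uniformly in $t,t'\in\tilde C$.
\end{lem}

\begin{proof}
The first assertion follows from $\phi-P\xi=\sum_h(h^*\chi)P(h^*\xi-\xi)$.
For $\xi'\in\mathcal{M}$ and $u\in\mathcal{H}_t$, the formula (\ref{leib}) gives
\begin{align*}
\langle\nabla_tP\xi',u\rangle&=Q(\Lie_v\xi',u)+Q(\xi',B'u),\\
\langle\nabla_{\bar t}P\xi',u\rangle&=Q(\Lie_{\bar v}\xi',u)+Q(\xi',Bu).
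\end{align*}
By Cartan's formula, $\Lie_v\xi'$ and $\Lie_{\bar v}\xi'$ are exact up to $O(s)$.
Hence Lemma \ref{curv} shows that, on compact sets,
\begin{equation}\label{deriv}
\begin{gathered}
\nabla_tP\xi'=O(\sqrt s),\qquad\nabla_{\bar t}P\xi'=O(1),\\
\langle\nabla_{\bar t}P\xi',u\rangle=O\bigl(e(u)^{1/2}+\sqrt s\,\|u\|\bigr).
\end{gathered}
\end{equation}
In particular, $\phi$ and $\nabla\phi$ are uniformly bounded, and
$$\nabla_t\phi=\sum_h(h^*\chi)\nabla_tP(h^*\xi)+\sum_h\partial_t(h^*\chi)\,P(h^*\xi-\xi)$$
tends to $0$ uniformly.
Integration by parts on the compact curve $C$ gives
$$\int_C\bigl(\|\nabla_{\bar t}\phi\|^2+\langle\Theta\phi,\phi\rangle\bigr)\nu=\int_C\|\nabla_t\phi\|^2\nu\longrightarrow0 .$$
We have $\langle\Theta\phi,\phi\rangle=e(\phi)+O(\sqrt s)$ and $e(\phi)\geq0$.
Therefore $\|\nabla_{\bar t}\phi\|$ and $e(\phi)^{1/2}$ tend to $0$ in $L^2(C)$.
By (\ref{deriv}), the derivative $dq$ is locally bounded and tends to $0$ in $L^2_{\mathrm{loc}}$.
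The second assertion now follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{lem}\label{fixed}
$I\mathcal{M}\subset\mathcal{N}$.
\end{lem}

\begin{proof}
By Lemma \ref{unip}, it suffices to show that $I^{k+1}\mathcal{M}\subset\mathcal{N}$ implies $I^k\mathcal{M}\subset\mathcal{N}$ for $k\geq1$.
The space $I^k\mathcal{M}$ is spanned by the elements $\xi=h^*\xi'-\xi'$ with $h\in\Gamma$ and $\xi'\in I^{k-1}\mathcal{M}$.
Lemma \ref{bochner} applies to $\xi$ and $\xi'$.
Since $\phi$ is $\Gamma$-invariant, we obtain
$$\|P\xi(t)\|^2=\langle P\xi,\phi\rangle(t)+o(1)=q(ht)-q(t)+o(1)=o(1)$$
locally uniformly.
\end{proof}

\begin{prop}\label{triv}
For all sufficiently small $s>0$, the bundle $\mathcal{H}^s$ is topologically isomorphic to a bundle pulled back from $\R/\Z$.
\end{prop}

\begin{proof}
Identify $\tilde C$ with $\R^2$, write $t_0$ for the origin, and choose a trivialization $\tilde X\cong F_{t_0}\times\R^2$.
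Parallel transport along the rays from $t_0$ identifies the coefficient bundle on $\tilde X$ with the pull-back of its restriction to $F_{t_0}$.
As the curvature is $-2\pi is\Lambda$, the two connections differ by $s$ times a fixed scalar $1$-form.
For $u\in\mathcal{H}^s_{(t_0,\theta)}$, let $Eu$ be its pull-back to $\tilde X$ under this identification.
Define
$$\Phi(t,\theta):\mathcal{H}^s_{(t_0,\theta)}\to\mathcal{H}^s_{(t,\theta)},\qquad u\mapsto(AEu)(t).$$
This map is $\mathcal{A}_s$-linear and is norm continuous in $(t,\theta)\in C\times\R/\Z$.

Take any sequence $(s_j,\theta_j)$ as above and any unit vectors $u_j$.
Then $\xi=(Eu_j)$ lies in $\mathcal{M}$, and $P\xi_j(t_0)=u_j$.
By Lemma \ref{fixed}, we can apply Lemma \ref{bochner} with $\xi'=\xi$.
It gives $\Phi(t_0,\theta_j)u_j-u_j\to0$ and
$$\|\Phi(t,\theta_j)u_j\|^2=q_j(t)+o(1)=q_j(t_0)+o(1)=1+o(1),$$
uniformly for $t$ in a compact fundamental domain.

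The sequences were arbitrary.
So, for all small $s$ and all $t$, $\theta$, and $u$, we have $\|\Phi(t_0,\theta)-1\|\leq\frac12$ and $\|\Phi(t,\theta)u\|\geq\frac12\|u\|$.
In a norm continuous family of operators which are uniformly bounded below, invertibility is an open and closed condition.
Since $C$ is connected, every $\Phi(t,\theta)$ is invertible.
\end{proof}

\begin{cor}\label{vanish}
For all $s\in\R$, $a\in H^1(G,\Z)$, and $b\in H^1(C,\Z)$,
$$\int_Xe^{s\lambda}\,\td=0\qquad\text{and}\qquad\int_X\rho^*a\cup f^*b\cup e^{s\lambda}\,\td=0 .$$
\end{cor}

\begin{proof}
Let $\ell$ be a loop in $C$ which is Poincar\'e dual to $b$.
For small $s>0$, the bundle $\mathcal{H}^s$ has degree zero on $C\times\{0\}$ and on the torus $\ell\times\R/\Z$ by Proposition \ref{triv}.
By Proposition \ref{index}, these degrees are the two integrals, up to sign.
Both integrals are polynomials in $s$.
\end{proof}

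\section{Numerical flatness of direct images}\label{final}
The class $\lambda$ need not be of type $(1,1)$.
We first replace it by an algebraic class.
For $x\in H^2(X,\R)$ and $0\leq k\leq n+1$, put
$$D_k(x)=\frac1{k!}\int_Xx^k\,\td_{n+1-k}.$$

\begin{lem}\label{hodge}
There is an $f$-ample line bundle $M$ such that $c_1(M|_F)$ is a positive multiple of $\omega$ and $D_k(c_1(M))=0$ for all $k$.
\end{lem}

\begin{proof}
Consider the affine space $\mathbb{A}=\lambda+W$ of classes restricting to $\omega$.
It is defined over $\Q$.
For $x\in\mathbb{A}$, we have $D_k(x+r[F])=D_k(x)+rd_k$, where $d_k\in\Q$ is independent of $x$ and $d_{n+1}=\omega^n/n!>0$.
Hence the functions
$$\Psi_k=D_k-\frac{d_k}{d_{n+1}}D_{n+1}$$
on $\mathbb{A}$ are invariant under translation by $[F]$.
They have degree at most two, since a product of three elements of $W$ is zero.
Thus their common critical locus $Z$ is an affine subspace defined over $\Q$.
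By Corollary \ref{vanish} and Lemma \ref{group}.2, we have $\lambda\in Z$ and $\Psi_k(\lambda)=0$.
So every $\Psi_k$ vanishes on $Z$.

Let a complex number $\zeta$ of modulus one act on $H^{p,q}(X)$ by $\zeta^{p-q}$.
This action preserves cup products, the Chern classes, the integral, and $\mathbb{A}$.
Hence it preserves $Z$.
Therefore the linear span of $Z$ is a rational Hodge substructure of $H^2(X)$, and restriction to $F$ maps it onto the line spanned by $\omega$.
Polarizable rational Hodge structures are semisimple, so $\omega$ lifts to a rational $(1,1)$-class $x$ in this span.
Since $x$ restricts to $\omega$, it lies in $Z$.

After adding a rational multiple of $[F]$, we have $D_{n+1}(x)=0$.
Then $D_k(x)=0$ for all $k$.
A positive multiple of $x$ is the class of a line bundle $M$.
It is $f$-ample, because it is numerically a positive multiple of $L$ on every fiber.
\end{proof}

\begin{lem}\label{notbig}
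$H^0(X,M^{\otimes k}(-F))=0$ for all $k>0$.
\end{lem}

\begin{proof}
Suppose that $\sigma$ is a nonzero section, with divisor $D$.
The class $c_1(M)+r[F]$ is ample for large $r$.
Adding $r[D]$ to it, we see that $c_1(M)=[\Omega_0]+\kappa[D]$ with a K\"ahler form $\Omega_0$ and $\kappa>0$.
Let $\Omega$ be a closed real $(1,1)$-form in $c_1(M)$ which is K\"ahler on the fibers.
Give $\mathcal{O}(D)$ a metric with first Chern form $(\Omega-\Omega_0)/\kappa$.
For $\delta>0$, put
$$\Omega_\delta=\Omega+\kappa\frac{i}{2\pi}\partial\db\log(|\sigma|^2+\delta),\qquad w_\delta=\frac{\delta}{|\sigma|^2+\delta}.$$
By the convexity of $y\mapsto\log(e^y+\delta)$, we have $\Omega_\delta\geq(1-w_\delta)\Omega_0+w_\delta\Omega$.
Hence $\Omega_\delta$ is K\"ahler on the fibers.
Moreover, there are $\varepsilon,R>0$, independent of $\delta$, such that $\Omega_\delta\geq(\varepsilon-Rw_\delta)f^*\nu$.

The map $\pi_2(F)\to\pi_2(X)$ is surjective, so $c_1(M)$ comes from $H^2(\pi_1(X),\R)$.
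Apply Lemma \ref{bundle} to the group $\pi_1(X)$ and the form $\Omega_\delta$, and let $\mathcal{H}$ be the resulting bundle on $C$.
By Proposition \ref{index} and Lemma \ref{hodge}, we have $\deg_\tau\mathcal{H}=0$ for every $s>0$.
Also, $\dim_\tau\mathcal{H}_t$ is a nonzero polynomial in $s$, so it is positive for small $s$.

Cover $X$ by finitely many coordinate polydiscs adapted to $f$, chosen independently of $\delta$.
On each of them, $V_s$ is holomorphically trivial with metric $e^{-s\psi}$, for a smooth scalar function $\psi$ depending on $\delta$.
The oscillation of $s\psi$ is at most $1$ when $s$ is small in terms of $\delta$.
For such $s$, the mean value inequality gives
$$|u|^2\leq R'\|u\|^2\,\Omega^n|_{F_t}\qquad(u\in\mathcal{H}_t),$$
with $R'$ independent of $\delta$, $s$, and $t$.
Lemma \ref{curv}.2, with both forms equal to $\Omega_\delta$, now gives
$$\Theta\geq2\pi s\Bigl(\varepsilon-RR'\int_{F_t}w_\delta\,\Omega^n\Bigr).$$
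As $\delta\to0$, the functions $w_\delta$ are bounded and tend to $0$ almost everywhere on $X$.
So we can fix $\delta$ such that the expression in parentheses has positive integral over $C$.
Taking traces, we obtain $\deg_\tau\mathcal{H}>0$ for small $s$, which is a contradiction.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{main} and Theorem \ref{quot}]
It remains to prove that $f:X\to C$ is isotrivial.
Replace $M$ by a power, so that it is $f$-very ample and its positive powers have no higher direct images.
Put $E_m=f_*M^{\otimes m}$ for $m\geq1$.
The Todd classes of the relative tangent and cotangent bundles agree up to sign in each degree.
Hence $\deg E_m=0$ by the Grothendieck--Riemann--Roch theorem and Lemma \ref{hodge}.

Suppose that $E_m$ is not semistable.
Then it has a semistable subbundle $E$ of positive slope.
Let $p\in C$ be the point under $F$.
The bundle $(\mathrm{Sym}^kE)(-p)$ is semistable and its slope tends to infinity, so it is globally generated for large $k$.
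The map $\mathrm{Sym}^kE\to E_{km}$ is nonzero because $X$ is integral.
Thus $M^{\otimes km}(-F)$ has a nonzero section, contrary to Lemma \ref{notbig}.

Therefore every $E_m$ is semistable of degree zero, i.e., numerically flat.
We now use the following result, which goes back to Cao \cite{Cao} (cf.\,\cite[Section 1.2]{Wa}).
Let a flat projective morphism with connected fibers to a projective manifold carry a relatively very ample line bundle, all of whose positive powers have numerically flat direct images.
Then it is a locally constant fibration.
In particular, all the fibers of $f$ are isomorphic.
\end{proof}

\section{Appendix: Twisted bundles and the index formula}\label{app}
The constructions in this section are known (cf.\,\cite{Gro}, \cite{Ma}, and \cite{HS}).
We include them in the form used above.

\begin{proof}[Proof of Lemma \ref{bundle}]
Let $\hat Y$ be the $G$-cover of $Y$, and choose $\chi\in C^\infty_c(\hat Y)$ with $\sum_{k\in G}k^*\chi=1$.
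For a normalized real $2$-cocycle $c$ on $G$, put
$$\psi_g(y)=\sum_k\chi(k^{-1}y)\,c(g,k),\qquad\eta=-\sum_k(k^*\chi)\,d\psi_k .$$
The cocycle identity gives $h^*\psi_g+\psi_h-\psi_{gh}=c(g,h)$ and $g^*\eta-\eta=d\psi_g$.
The form $d\eta$ descends to $Y$ and represents $\rho^*[c]$ up to sign.
Choosing $c$ suitably and adding a $1$-form from $Y$ to $\eta$, we may assume that $d\eta=\Lambda$.

Let $\pi_s$ be the projective left regular representation on $\ell^2(G)$ with $\pi_s(g)\pi_s(h)=e^{-2\pi isc(g,h)}\pi_s(gh)$.
Let $\mathcal{A}_s$ be its commutant, with the standard trace.
The sections of $V_s$ are the maps $u:\hat Y\to\ell^2(G)$ with
$$u(gy)=e^{2\pi is\psi_g(y)}\pi_s(g)u(y),$$
and the connection is $d-2\pi is\eta$.
This proves assertion 1.

Twisting by a character only multiplies $\pi_s$ by that character.
As $s_j\to0$, the multipliers $e^{-2\pi is_jc(g,h)}$ tend to $1$.
Also, $s_j\psi_g$ and $s_j\eta$ tend to $0$ with all derivatives on compact sets.
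Hence the ultraproduct of the representations is a genuine unitary representation of $G$, and $V_\infty$ is its flat bundle.
The statements on bounded sequences follow from Taylor's formula and equicontinuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{index}]
By Lemma \ref{gap}, the fiberwise Dolbeault operator on $V$-valued $(n,*)$-forms has kernel $H$ and a uniform spectral gap.
The projections onto the kernels are Riesz integrals, so they vary smoothly.
They form a bundle $\mathcal{H}$ of finitely generated projective modules, which represents the index of the family in $K_0(C(\Sigma)\otimes\mathcal{A}_s)$.

Choose a complex structure on $\Sigma$, so that $Y$ is almost complex.
Push-forward in $K$-theory is compatible with composition \cite{CS}.
Hence the Dolbeault--Dirac operator of $\Sigma$ twisted by $\mathcal{H}$ has the same index in $K_0(\mathcal{A}_s)$ as that of $Y$ twisted by $K_{Y/\Sigma}\otimes V$.

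We use the Mishchenko--Fomenko index theorem in the form of \cite[Section 6]{Sch}.
On a closed almost complex manifold, the trace of the index of this operator twisted by a bundle $\mathcal{E}$ of finitely generated projective modules is $\int\mathrm{Td}\cdot\mathrm{ch}_\tau(\mathcal{E})$.
Here $\mathrm{ch}_\tau(\mathcal{E})$ is computed from any connection and depends only on the $K$-theory class of $\mathcal{E}$.
Since $\mathrm{ch}_\tau(V)=e^{\Xi}$, applying this on a fiber gives the formula for $\dim_\tau H$.
Applying it on $\Sigma$ and on $Y$ gives
$$\deg_\tau\mathcal{H}+(1-g_\Sigma)\dim_\tau H=\int_Ye^{\Xi}\,\td+(1-g_\Sigma)\int_Fe^{\Xi}\,\td,$$
where $g_\Sigma$ is the genus of $\Sigma$.
This proves the formula for the degree.
\end{proof}

\begin{thebibliography}{JKLM}
\bibitem[Be1]{Be1} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations, Ann. of Math. 169 (2009).
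\bibitem[Be2]{Be2} B. Berndtsson, Strict and non strict positivity of direct image bundles, Math. Z. 269 (2011).
\bibitem[Cao]{Cao} J. Cao, Albanese maps of projective manifolds with nef anticanonical bundles, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[CS]{CS} A. Connes and G. Skandalis, The longitudinal index theorem for foliations, Publ. RIMS 20 (1984).
\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).
\bibitem[DDJ]{DDJ} L. F. Di Cerbo, A. Dranishnikov, and E. Jauhari, Symplectically aspherical K\"ahler manifolds, scalar curvature, and the fundamental group, arXiv:2607.05170.
\bibitem[FG]{FG} W. Fischer and H. Grauert, Lokal-triviale Familien kompakter komplexer Mannigfaltigkeiten, Nachr. Akad. Wiss. G\"ottingen (1965).
\bibitem[Gri]{Gri} P. Griffiths, Periods of integrals on algebraic manifolds III, Publ. Math. IH\'ES 38 (1970).
\bibitem[Gro]{Gro} M. Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory, J. Differential Geom. 33 (1991).
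\bibitem[HS]{HS} B. Hanke and T. Schick, The strong Novikov conjecture for low degree cohomology, Geom. Dedicata 135 (2008).
\bibitem[JKLM]{JKLM} A. Javanpeykar, T. Kr\"amer, C. Lehn, and M. Maculan, The monodromy of families of subvarieties on abelian varieties, arXiv:2210.05166.
\bibitem[LS]{LS} B. Lawrence and W. Sawin, The Shafarevich conjecture for hypersurfaces in abelian varieties, arXiv:2004.09046.
\bibitem[Li]{Li} D. Lieberman, Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds, Lecture Notes in Math. 670, Springer, 1978.
\bibitem[LSZ]{LSZ} X. L\"u, R. Sun, and K. Zuo, Topological hyperbolicity of moduli spaces of elliptic surfaces, arXiv:2103.12490.
\bibitem[Ma]{Ma} V. Mathai, The Novikov conjecture for low degree cohomology classes, Geom. Dedicata 99 (2003).
\bibitem[Nag]{Nag} I. Nagamachi, Criteria for good reduction of hyperbolic polycurves, arXiv preprint, 2018.
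\bibitem[Sch]{Sch} T. Schick, $L^2$-index theorems, $KK$-theory, and connections, New York J. Math. 11 (2005), arXiv:math/0306171.
\bibitem[VZ]{VZ} E. Viehweg and K. Zuo, Base spaces of non-isotrivial families of smooth minimal models, in Complex Geometry (G\"ottingen, 2000), Springer, 2002.
\bibitem[Wa]{Wa} J. Wang, Structure of projective varieties with nef anticanonical divisor: the case of log terminal singularities, Math. Ann. 384 (2022), arXiv:2005.05782.
\end{thebibliography}

\end{document}
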